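# Matsushima's theorem for Shimura varieties in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be the special fiber of a compact Shimura variety of Hodge type at an odd prime of good reduction. We prove that the cohomology of any constructible $\ell$-adic complex on the stack of $G$-zips is the Hecke invariant cohomology of its pullback to $S$. Hence on every closed union of Ekedahl-Oort strata the Hecke invariant classes are exactly the tautological ones. We deduce this from a theorem on Igusa varieties: the trivial representation occurs exactly once in their cohomology, in degree $0$. The main new input is an equidistribution theorem for Dieudonné modules over a fixed finite field.

## Introduction

#### Tautological classes and Hecke operators

Let $(G,X)$ be a Shimura datum of Hodge type with $G^{\rm ad}$ anisotropic over $\mathbb Q$, and let $p>2$ be a prime of good reduction. The special fiber $S$ is smooth and projective, say of dimension $d$. It has a smooth morphism
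$$\zeta\colon S\longrightarrow G\text{-}\mathtt{Zip}^\mu ,$$
and the preimages of points are the Ekedahl-Oort strata $S_w$ ([Zh]).

Wedhorn and Ziegler [WZ] determined the tautological ring of $S$, which is generated by the Chern classes of automorphic bundles. It is isomorphic to the Chow ring of $G\text{-}\mathtt{Zip}^\mu$ and to the cohomology of the compact dual $X^\vee$, and the classes $[\overline S_w]$ form a basis.

Let $\mathcal H$ be the prime-to-$p$ Hecke algebra. We call a class *Hecke invariant* if each Hecke operator acts on it by its degree. By Matsushima's formula, the Hecke invariant classes in $H^\bullet(S,\overline{\mathbb Q}_\ell)$ are the tautological ones. That argument uses harmonic forms on the generic fiber, so it does not apply to the strata, which exist only in characteristic $p$. We show that the conclusion holds for all strata and with arbitrary coefficients from $G\text{-}\mathtt{Zip}^\mu$.

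**Theorem 1** (Theorem 5.2). *For every $\mathscr G\in D^b_c(G\text{-}\mathtt{Zip}^\mu,\overline{\mathbb Q}_\ell)$, pullback is an isomorphism*
$$H^\bullet(G\text{-}\mathtt{Zip}^\mu,\mathscr G)\xrightarrow{\ \sim\ }H^\bullet(S,\zeta^*\mathscr G)^{\mathcal H}.$$
*The degree character is not a subquotient of the quotient of $H^\bullet(S,\zeta^*\mathscr G)$ by this subspace.*

**Corollary 2** (Corollary 5.3).

1. *An Ekedahl-Oort stratum has no nonzero Hecke invariant cohomology class of positive degree.*
2. *Let $Z\subseteq S$ be a closed union of Ekedahl-Oort strata. The ring $H^\bullet(Z,\overline{\mathbb Q}_\ell)^{\mathcal H}$ is generated by the Chern classes of automorphic bundles. The classes $[\overline S_w]$ with $S_w\subseteq Z$ form a basis of the Hecke invariant homology of $Z$.*

Theorem 5.1 gives a version for truncations of higher level, which covers Newton strata and central leaves.

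#### Igusa varieties

Both results follow from a theorem on the Igusa varieties $\mathrm{Ig}_b$. Their cohomology, taken at infinite level, is a representation of $G(\mathbb A_f^p)$.

**Theorem 3** (Theorem 4.2). *For every $b\in B(G,\mu^{-1})$, the trivial representation of $G(\mathbb A_f^p)$ occurs exactly once as a subquotient of $H^\bullet(\mathrm{Ig}_b,\overline{\mathbb Q}_\ell)$, namely as the constants in $H^0$.*

The closest earlier results concern degree $0$. Kret and Shin [KS] computed $H^0(\mathrm{Ig}_b)$ for non-basic $b$ and deduced the discrete part of the Hecke orbit conjecture. Van Hoften and Xiao [vHX] determined the components geometrically. Neither paper assumes compactness. For compact Shimura varieties, Theorem 3 extends the discrete Hecke orbit theorem to all cohomological degrees, and its proof does not use the case of degree $0$.

Trace formulas for the alternating sum of the cohomology are due to Shin, Mack-Crane and Bertoloni Meli-Shin (see [Ma], [BMS]). We use neither these formulas nor any endoscopic classification.

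#### Equidistribution of Dieudonné modules

Fix a finite field $\mathbb F_q$ over which $S$ is defined and $G$ splits. A fixed point of the $q$-Frobenius composed with a Hecke correspondence has a Dieudonné module with $G$-structure over $\mathbb F_q$.

**Theorem 4** (Theorem 3.3). *There is a sequence of nonnegative Hecke operators of degree $1$ for which these Dieudonné modules become equidistributed with respect to Haar measure.*

In [KS] the Hecke operator is fixed and the power of Frobenius grows, which isolates one cohomological degree. Here $q$ is fixed and the Hecke operator grows, which isolates one system of eigenvalues in all degrees. The proof of Theorem 3 has three steps.

**1. A lower bound from special points.** Most fixed points of a large Hecke correspondence in characteristic $0$ are special points whose Galois group contains the Weyl group. We impose this by local conditions, as Prasad and Rapinchuk [PR] do. Galois conjugation then shows that all $p$-adic CM types occur equally often among these points. Reducing them modulo $p$ bounds the distribution of Dieudonné modules from below by Haar measure. The count inside one isogeny class follows Kottwitz [Ko92] and Kisin [Ki17].

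**2. The total mass.** The total mass is the trace of Frobenius on the tautological ring of $S$. This equals the total Haar measure, so the lower bound is an equality. We obtain the Euler characteristic of the part of $H^\bullet(\mathrm{Ig}_b)$ that belongs to the trivial representation.

**3. Absence of cancellation.** The Igusa sheaf of Daniels, van Hoften, Kim and Zhang [DHKZ] is perverse. We compare it with the constant sheaf. At a minimal $b$ where Theorem 3 fails, the failure lies in the middle degree, which contradicts Step 2. This use of a minimal stratum goes back to Caraiani and Scholze [CS].

#### Scope

Our results concern $\ell$-adic cohomology, and compactness is used in all three steps. We do not show that Hecke invariant classes in Chow groups are tautological. We also do not settle the conjecture of [WZ] on the tautological Chow ring in characteristic $0$.

#### Structure of the paper

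Section 1 contains preliminaries on Hecke modules. Section 2 relates Igusa varieties to stacks of truncated shtukas. Theorem 4 is proved in Section 3, Theorem 3 in Section 4, and the remaining results in Section 5.

### Notation

Let $k=\overline{\mathbb F}_p$, $O_L=W(k)$ and $L=O_L[1/p]$, with Frobenius $\sigma$. Fix a prime $\ell\ne p$, an isomorphism $\Lambda:=\overline{\mathbb Q}_\ell\cong\mathbb C$, and embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\overline{\mathbb Q}_p$. Cohomology is geometric and has coefficients in $\Lambda$ unless others are given. Traces on cohomology are alternating sums.

The datum $(G,X)$ is as in the introduction, with reflex field $E$ and Hodge cocharacter $\mu$. We also write $G$ for a reductive model over $\mathbb Z_p$. Let $W$ be the Weyl group, and put
$$\chi=\#(W\mu)=\dim H^\bullet(X^\vee).$$

The level is $K=G(\mathbb Z_p)K^p$ with $K^p$ neat. Let $\tilde S$ be the limit over $K^p$ of the special fibers of the canonical integral models ([Ki10]). Then $S=\tilde S/K^p$, and $S$ is projective by [MP].

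A Siegel embedding attaches to each point $x$ an abelian variety $A_x$ with tensors. We use the normalizations of [Ki17]. Thus the Frobenius of the Dieudonné module at a point of $\tilde S(k)$ has the form $b\sigma$ with
$$b\in G(O_L)\upsilon(p)G(O_L),\qquad \upsilon=\sigma(\mu^{-1}).$$

The Kottwitz map of a reductive group $M$ over $\mathbb Q_p$ is denoted by $\kappa_M$. A class in $B(M)$ is determined by its Newton point and its image under $\kappa_M$. For a torus, $\kappa_T$ is a bijection onto the Galois coinvariants of $X_*(T)$ ([Ko97]). We write $\lambda^\natural$ for the class of a cocharacter $\lambda$. An element is *strongly regular* if its centralizer is a maximal torus.

## 1. Hecke Modules

### 1.1 Negligible Modules

Let $\mathcal H=C_c(K^p\backslash G(\mathbb A_f^p)/K^p,\Lambda)$, where $K^p$ has volume $1$. Its degree character is $\deg f=\int f$. An *averaging operator* is a nonnegative element of degree $1$.

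A prime $v\neq p$ is *good* if $K^p$ has a hyperspecial subgroup $K_v$ as a direct factor. The letter $\Sigma$ always denotes a finite set of good primes. We put $K_\Sigma=\prod_{v\in\Sigma}K_v$ and let $\mathcal H^\Sigma\subseteq\mathcal H$ be the Hecke algebra away from $p$ and $\Sigma$.

**Definition 1.1.** An $\mathcal H$-module, or a sheaf of such modules, is *negligible* if for every $\Sigma$ it is killed by an element of $\mathcal H^\Sigma$ of degree $1$.

For a finite-dimensional module $V$, let $e_\Sigma(V)$ be the multiplicity of $\deg$ among the Jordan-Hölder factors of $V$ over $\mathcal H^\Sigma$. It is nondecreasing in $\Sigma$. We write $e(V)$ for its eventual value.

Negligible modules form a Serre subcategory. By the Chinese remainder theorem, a finite-dimensional $V$ is negligible if and only if $e(V)=0$. The number $e$ is additive in exact sequences and is unchanged by passage to the contragredient. We call a map an *equivalence* if its kernel and cokernel are negligible.

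**Lemma 1.2.** *Let $V$ be a finite-dimensional $\mathcal H^\Sigma$-module and let $\Omega\subset G(\mathbb A_f^{p,\Sigma})$ be compact. There is an averaging operator $t\in\mathcal H^\Sigma$ with support containing $\Omega$ such that $1$ is not an eigenvalue of $t$ on any Jordan-Hölder factor of $V$ other than $\deg$.*

*Proof.* Some $t_0$ of degree $1$ kills all these factors $M$. Choose finitely many double cosets covering $\Omega$ and the support of $t_0$. On the affine space of functions of degree $1$ supported on them, the polynomial $\prod_M\det(1-t\mid M)$ is nonzero. It is therefore nonzero at a point with positive real coordinates. ∎

### 1.2 Invariant Classes in Characteristic Zero

Invariant differential forms give a subring $H^\bullet(X^\vee)$ of the cohomology of the complex Shimura variety at every level. It is generated by Chern classes of automorphic bundles.

**Lemma 1.3.** *Let $K'$ be obtained from $K$ by shrinking its components at $p$ and $\Sigma$. For a suitable hermitian norm on $H^\bullet(Sh_{K'}(\mathbb C))$, every averaging operator $t\in\mathcal H^\Sigma$ has norm at most $1$. If the support of $t$ contains a sufficiently large compact set, then $t^j$ converges to the orthogonal projector onto $H^\bullet(X^\vee)$.*

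*Proof.* By Matsushima's formula, the cohomology is a finite sum of spaces $H^\bullet(\mathfrak g,K_\infty;\pi_\infty)\otimes\pi_f^{K'}$ with $\pi$ unitary. The trivial representation contributes $H^\bullet(X^\vee)$. This proves the bound on the norm.

Suppose that the support of $t$ contains $1$. By strict convexity, an eigenvector of $t$ with eigenvalue of modulus $1$ is fixed by every element of the support. If the support is large, the vector is fixed by $G(\mathbb A_f^{p,\Sigma})$, because the space is finite-dimensional.

The group $G$ is unramified at $p$ and at $\Sigma$. Hence $G(\mathbb Q)G(\mathbb A_f^{p,\Sigma})$ is dense in $G(\mathbb A)$ by weak approximation ([Sa, Cor. 3.5]). So only the trivial automorphic representation contains such a vector. ∎

By smooth and proper base change, $H^\bullet(S)$ is the direct sum of $H^\bullet(X^\vee)$ and a negligible module.

## 2. Truncated Shtukas and Igusa Varieties

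We work with perfect schemes and stacks. Perfection does not change étale cohomology, and we omit it from the notation.

### 2.1 The Stacks $\mathtt{Sht}_n$

Let $\mathcal L$ be the group $R\mapsto G(W(R))$, and let $\mathcal L^n$ be the kernel of reduction modulo $p^n$. Put
$$\theta(h)=\upsilon(p)\sigma(h)\upsilon(p)^{-1},\qquad \mathcal E=\mathcal L\cap\theta^{-1}(\mathcal L),\qquad \mathcal E^n=\mathcal L^n\cap\theta^{-1}(\mathcal L^n).$$
As $\upsilon$ is minuscule, $\mathcal E$ is the preimage of a parabolic subgroup $P$ of the special fiber of $G$, with $\dim G/P=d$. The root group decomposition shows that $\mathcal E^n$ is connected and that $\mathcal L^n/\mathcal E^n$ is an affine space of dimension $d$.

The element $g\upsilon(p)$ is $\sigma$-conjugated by $h\in\mathcal E$ to $hg\theta(h)^{-1}\upsilon(p)$. This induces an action of $\mathcal E_n=\mathcal E/\mathcal E^n$ on $\mathcal L_n=\mathcal L/\mathcal L^n$. We set
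$$\mathtt{Sht}_n=[\mathcal E_n\backslash\mathcal L_n].$$
This stack is perfectly smooth of dimension $0$. For every $\mathbb F_q$ over which it is defined,
$$\#\mathcal E_n(\mathbb F_q)\cdot\#(G/P)(\mathbb F_q)=q^d\,\#\mathcal L_n(\mathbb F_q).\tag{2.1}$$

The Dieudonné crystal with its tensors defines a $G(\mathbb A_f^p)$-invariant morphism $\tilde S\to[\mathcal E\backslash\mathcal L]$, and hence morphisms
$$\zeta_n\colon S\longrightarrow\mathtt{Sht}_n .$$
The group $\mathcal E_1$ is the zip group. Up to universal homeomorphism, $\zeta_1$ is the morphism $\zeta$ (see [XZ, §5.3, §7.2]).

For $n'\ge n$, each geometric fiber of $\rho\colon\mathtt{Sht}_{n'}\to\mathtt{Sht}_n$ is the quotient of an affine space by a connected unipotent group of the same dimension. So the trace map is an isomorphism
$$R\rho_!\Lambda\xrightarrow{\ \sim\ }\Lambda.\tag{2.2}$$

### 2.2 The Fibers of $\zeta_n$

We recall some facts on Igusa varieties (see [KS, §§5–6]). Every class in $B(G,\mu^{-1})$ contains an element $b=g\upsilon(p)$ with $g\in G(O_L)$. Let $J_b$ be its $\sigma$-centralizer and put $\Gamma=J_b(\mathbb Q_p)\cap G(O_L)$.

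The central leaf $C\subseteq S$ is the locus where the Dieudonné module with tensors is isomorphic to the one given by $b$. It is smooth of pure dimension $d_b=\langle2\rho_G,\nu_b\rangle$, where $2\rho_G$ is the sum of the positive roots and $\nu_b$ is the Newton point. The scheme of such isomorphisms is the Igusa variety $\mathrm{Ig}_b$ of level $K^p$. It is a pro-étale $\Gamma$-torsor over $C$, and the action of $\Gamma$ extends to $J_b(\mathbb Q_p)$.

By Vasiu's boundedness theorem [Vas, 1.2], there is an $n_0$ such that $g$ modulo $p^{n_0}$ determines $g\upsilon(p)$ up to $\sigma$-conjugation by $G(O_L)$, for all $g$.

Let $z\in\mathtt{Sht}_n(k)$ be the image of $g$, let $A_n\subseteq\mathcal E_n$ be its stabilizer, and let $Y_z$ be the fiber of $\zeta_n$ over $z$. Put $\Gamma_n=\ker(\Gamma\to\pi_0(A_n))$.

**Lemma 2.3.**

1. *The $\Gamma_n$ form a basis of neighborhoods of $1$ in $\Gamma$.*
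2. *For $n\geq n_0$, the scheme $Y_z$ is a torsor under a connected unipotent group over a disjoint union of $m_n\ge1$ copies of $\mathrm{Ig}_b/\Gamma_n$. This description is Hecke equivariant.*

*Proof.* We have $\Gamma=\varprojlim A_n(k)$. Since $\Gamma$ is compact, its image in each $A_n(k)$ is finite, and $\Gamma_n$ is open.

For fixed $n$, the images of the identity components $A_{n'}^0$ in $A_n$ stabilize to a connected group $B_n$. The maps $B_{n+1}\to B_n$ are surjective. Thus $B_n(k)$ lies in the image of $\Gamma$, and so $B_n=1$. It follows that $\Gamma_{n'}\subseteq\mathcal E^n(k)$ for large $n'$, which proves (1).

For $n\ge n_0$, the fiber $Y_z$ is an $A_n$-torsor over $C$. Truncation identifies it with $\mathrm{Ig}_b\times^\Gamma A_n$. The group $A_1^0$ is unipotent by [PWZ, Thm. 8.1], and so is the kernel of $\mathcal E_n\to\mathcal E_1$. Hence $A_n^0$ is unipotent. Finally, $Y_z/A_n^0=\mathrm{Ig}_b\times^\Gamma\pi_0(A_n)$. ∎

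## 3. Equidistribution of Dieudonné Modules

In this section $q=p^r$ is such that $S$ is defined over $\mathbb F_q$ and $G$ splits over $\mathbb Z_q=W(\mathbb F_q)$. We give $G(\mathbb Z_q)$ volume $1$ and put
$$D=G(\mathbb Z_q)\upsilon(p)G(\mathbb Z_q),\qquad \operatorname{vol}(D)=\#(G/P)(\mathbb F_q).$$
A *test function* is a locally constant function on $D$ that is invariant under $\sigma$-conjugation by $G(\mathbb Z_q)$. We extend it by zero to $G(\mathbb Q_q)$.

### 3.1 Twisted Points

Let $\Phi$ be the $q$-Frobenius of $\tilde S$, and let $F$ be the operator it induces on cohomology.

**Definition 3.1.** A *twisted point* is a pair $(y,g)\in\tilde S(k)\times G(\mathbb A_f^p)$ with $\Phi(y)g=y$. We identify $(y,g)$ with $(yc,c^{-1}gc)$ for $c\in K^p$.

The equation $\Phi(y)g=y$ descends the Dieudonné module at $y$, with its tensors, to $\mathbb Z_q$. By Lang's theorem we obtain an element $\delta(y,g)\in D$, well defined up to $\sigma$-conjugation by $G(\mathbb Z_q)$. For $f\in\mathcal H$ and a test function $\varphi$, put
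$$\mathcal N(f,\varphi)=\sum_{(y,g)}f(g)\,\varphi(\delta(y,g)).$$
This is a finite sum over twisted points.

Let $\mathscr G$ be a constructible complex on $\mathtt{Sht}_n$ over $\mathbb F_q$. Its Frobenius traces define a test function $\varphi_{\mathscr G}$, and
$$\operatorname{tr}\bigl(F f\mid H^\bullet(S,\zeta_n^*\mathscr G)\bigr)=\mathcal N(f,\varphi_{\mathscr G}).\tag{3.2}$$
This is the Lefschetz-Verdier formula. Since $S$ is proper and Hecke correspondences are étale, the local terms are the naive ones for every $q$ ([Var, Thm. 2.3.2]).

**Theorem 3.3.** *Let finitely many test functions, a set $\Sigma_0$ and a number $\varepsilon>0$ be given. There are a set $\Sigma\supseteq\Sigma_0$ and a compact set $\Omega\subset G(\mathbb A_f^{p,\Sigma})$ with the following property. For every averaging operator $t\in\mathcal H^\Sigma$ whose support contains $\Omega$, and for each given test function $\varphi$,*
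$$\limsup_{j\to\infty}\Bigl|\,\mathcal N(t^j,\varphi)-\int_D\varphi\,\Bigr|\le\varepsilon .$$

Theorem 4 follows by a diagonal argument. The proof of Theorem 3.3 occupies the next three subsections.

### 3.2 Local Preparations

Let $\delta\in D$ have strongly regular norm $\mathrm N\delta=\delta\sigma(\delta)\cdots\sigma^{r-1}(\delta)$. The $\sigma$-centralizer $T'$ of $\delta$ in $G(\mathbb Q_q)$ is a torus over $\mathbb Q_p$. Its base change to $\mathbb Q_q$ is the centralizer of $\mathrm N\delta$, and $\mathrm N\delta\in T'(\mathbb Q_p)$. The following lemma refines [Ki17, 2.2.2].

**Lemma 3.4.** *There are a maximal torus $T\subseteq G_{\mathbb Q_p}$, a cocharacter $\lambda\in X_*(T)$ conjugate to $\mu^{-1}$, and $a\in G(L)$ such that*
$$a^{-1}T'_La=T_L,\qquad b:=a^{-1}\delta\sigma(a)\in T(L),\qquad\kappa_T(b)=\lambda^\natural .$$

*Proof.* The conjugacy class of the embedding of $T'$ in $G$ is Galois stable. As $G_{\mathbb Q_p}$ is quasi-split, the class contains an embedding defined over $\mathbb Q_p$ ([Ko82, Cor. 2.2]). Let $T_0$ be its image. By Steinberg's theorem this embedding is conjugation by $a_0^{-1}$ for some $a_0\in G(L)$. The element $b_0=a_0^{-1}\delta\sigma(a_0)$ centralizes $T_0$, so $b_0\in T_0(L)$.

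Let $M$ be the centralizer of the maximal split subtorus of $T_0$. After conjugation by $G(\mathbb Q_p)$, it is a standard Levi subgroup for a Borel pair over $\mathbb Z_p$. Let $N$ be the unipotent radical of the Borel subgroup.

The Iwasawa decomposition of $a_0^{-1}$ gives an $m\in M(L)$ such that $N(L)m^{-1}b_0\sigma(m)$ meets $G(O_L)\upsilon(p)G(O_L)$. The Iwasawa decomposition in $M$ gives a cocharacter $\upsilon'$ with
$$m^{-1}b_0\sigma(m)\in (N\cap M)(L)\,\upsilon'(p)\,M(O_L).$$
Since $\upsilon$ is minuscule, $\upsilon'$ is conjugate to $\upsilon$. Choose $\lambda\in X_*(T_0)$ conjugate in $M$ to $\sigma^{-1}(\upsilon')$. Then $\lambda$ is conjugate to $\mu^{-1}$ in $G$, and $\kappa_M(b_0)$ is the class of $\lambda$.

The torus $T_0$ is elliptic in $M$, so $\kappa_{T_0}(b_0)-\lambda^\natural$ is torsion. Represent this class by $c\in T_0(L)$. The Newton point of $c$ and $\kappa_G(c)$ both vanish, so $c=a_1^{-1}\sigma(a_1)$ with $a_1\in G(L)$. Conjugation by $a_1$ is then a $\mathbb Q_p$-isomorphism of $T_0$ onto a torus $T\subseteq G_{\mathbb Q_p}$, and
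$$a_1b_0\sigma(a_1)^{-1}=a_1(b_0c^{-1})a_1^{-1}.$$
We transport $\lambda$ to $T$ and take $a=a_0a_1^{-1}$. ∎

Conjugation by $a^{-1}$ identifies $T'$ with $T$ over $\mathbb Q_p$. For $u\in T(\mathbb Q_p)$ put
$$\delta_u=u\delta,\qquad\gamma_u=\mathrm N\delta_u=u^r\,\mathrm N\delta\in T(\mathbb Q_p).$$
Choose a compact open subgroup $U\subseteq T(\mathbb Q_p)$ so small that the following hold.

(a) The map $u\mapsto u^r$ is injective on $U$, and $\kappa_T(U)=0$.

(b) For $u,u'\in U$, the element $\gamma_u$ is strongly regular and no nontrivial element of $W$ carries $\gamma_u$ to $\gamma_{u'}$.

We call a test function *small* if it is nonnegative and supported on the $G(\mathbb Q_q)$-$\sigma$-conjugates of $U\delta$, for some such $\delta$ and $U$. We write $O$ and $TO$ for orbital and twisted orbital integrals, formed with one fixed Haar measure on $T(\mathbb Q_p)$.

**Lemma 3.5.** *The $\sigma$-conjugates of $U\delta$ form an open subset of $G(\mathbb Q_q)$. For a small $\varphi$ supported there, there is a nonnegative $f_p\in C_c^\infty(G(\mathbb Q_p))$, supported on the conjugates of the $\gamma_u$, such that*
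$$O_{\gamma_u}(f_p)=TO_{\delta_u}(\varphi)\quad(u\in U),\qquad\int f_p=\int\varphi .$$

*Proof.* Consider the maps
$$T(\mathbb Q_p)\backslash G(\mathbb Q_q)\times U\to G(\mathbb Q_q),\quad (g,u)\mapsto g^{-1}\delta_u\sigma(g),$$
$$T(\mathbb Q_p)\backslash G(\mathbb Q_p)\times U\to G(\mathbb Q_p),\quad (g,u)\mapsto g^{-1}\gamma_ug .$$
They are injective by (a) and (b). The second has Jacobian
$$\Delta(u)=|r|_p^{\dim T}\,\bigl|\det(1-\operatorname{Ad}\gamma_u\mid\mathfrak g/\mathfrak t)\bigr|_p\neq0 .$$

The Jacobian of the first is the absolute value of the $\mathbb Q_p$-determinant of $1-\operatorname{Ad}(\delta_u)\sigma$ on $\mathfrak g_{\mathbb Q_q}/\mathfrak t'$. On $\mathfrak t'_{\mathbb Q_q}/\mathfrak t'$ this determinant is $r^{\dim T}$. On $\mathfrak g_{\mathbb Q_q}/\mathfrak t'_{\mathbb Q_q}$ it is $\det(1-\operatorname{Ad}\gamma_u)$, because a $\sigma$-linear operator $A$ satisfies $\det_{\mathbb Q_p}(1-A)=\det_{\mathbb Q_q}(1-A^r)$. So both maps are open embeddings with Jacobian $\Delta$.

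Choose a nonnegative $\beta\in C_c^\infty(T(\mathbb Q_p)\backslash G(\mathbb Q_p))$ of integral $1$, and set $f_p(g^{-1}\gamma_ug)=\beta(g)\,TO_{\delta_u}(\varphi)$. Both $\int f_p$ and $\int\varphi$ equal $\int_U\Delta(u)\,TO_{\delta_u}(\varphi)\,du$. ∎

The next lemma is a quantitative form of the construction of generic elements in [PR].

**Lemma 3.6.** *For all $\Sigma_0$ and $\varepsilon>0$, there are a set $\Sigma\supseteq\Sigma_0$ and a compact open $\mathcal U\subseteq K_\Sigma$ of volume at least $1-\varepsilon$ with the following property. Suppose that $\gamma\in G(\mathbb Q)$ is strongly regular and is conjugate at $\Sigma$ to an element of $\mathcal U$. Then the image of $\operatorname{Gal}(\overline{\mathbb Q}/E)$ in the automorphism group of $X_*(\operatorname{Cent}_G\gamma)$ contains $W$.*

*Proof.* Let $E'\supseteq E$ be a Galois number field that splits $G$. Consider good primes $v$ that split completely in $E'$, and choose a place of $\overline{\mathbb Q}$ over each of them.

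For a conjugacy class $\mathfrak c\subseteq W$, let $\mathcal U_{v,\mathfrak c}\subseteq K_v$ be the set of elements whose reduction is regular semisimple and lies in a torus of type $\mathfrak c$. Its volume tends to $\#\mathfrak c/\#W$ as $v\to\infty$.

Choose disjoint sets $\Sigma_{\mathfrak c}$, each consisting of $s$ primes for which this volume exceeds $1/(2\#W)$. Let $\Sigma$ be their union with $\Sigma_0$. Let $\mathcal U$ be the set of elements of $K_\Sigma$ that, for each $\mathfrak c$, have component in $\mathcal U_{v,\mathfrak c}$ at some $v\in\Sigma_{\mathfrak c}$. The complement of $\mathcal U$ has volume at most $\#W\,(1-1/(2\#W))^s$, which is less than $\varepsilon$ for large $s$.

For $\gamma$ as in the statement, the image of $\operatorname{Gal}(\overline{\mathbb Q}/E')$ is a subgroup of $W$. Frobenius elements show that it meets every conjugacy class. By Jordan's lemma it is $W$. ∎

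### 3.3 Special Points

Fix a small $\varphi$, with $T,\lambda,b,U,f_p$ as above. Fix $\Sigma$ and $\mathcal U$ as in Lemma 3.6, and a nonnegative $f\in\mathcal H^\Sigma$. Put
$$\mathbf f=f_p\otimes1_{\mathcal U}\otimes f\in C_c^\infty(G(\mathbb A_f)).$$

Let $\mathcal P$ be the set of $G(\mathbb Q)$-orbits of pairs $c=(h,\gamma)\in X\times G(\mathbb Q)$ with $\gamma$ strongly regular, $\gamma h=h$ and $O_\gamma(\mathbf f)\ne0$. The homomorphism $h$ factors through the torus $T_c=\operatorname{Cent}_G\gamma$. Put
$$w(c)=\operatorname{vol}\bigl(T_c(\mathbb Q)\backslash T_c(\mathbb A_f)\bigr)\,O_\gamma(\mathbf f).$$

A point $[h,a]$ of $G(\mathbb Q)\backslash X\times G(\mathbb A_f)$ is fixed by $g$ exactly when $g=a^{-1}\gamma a$ for some $\gamma\in G(\mathbb Q)$ fixing $h$. If $\mathbf f(g)\ne0$, then $\gamma$ is strongly regular. The fixed point is therefore nondegenerate, and it has index $1$ by holomorphy. So $\mathcal P$ is finite, and the Lefschetz formula on the complex Shimura variety reads
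$$\operatorname{tr}\bigl(\mathbf f\mid H^\bullet(Sh(\mathbb C))\bigr)=\sum_{c\in\mathcal P}w(c).\tag{3.7}$$

For $c\in\mathcal P$, the element $\gamma$ is $G(\mathbb Q_p)$-conjugate to a unique $\gamma_u$. The conjugation gives a well-defined isomorphism $T_{c,\mathbb Q_p}\cong T$. Let $\lambda_c\in W\lambda\subset X_*(T)$ be the image of $\mu_h^{-1}$, and put $\mathcal P_\lambda=\{c\in\mathcal P\mid\lambda_c=\lambda\}$.

**Lemma 3.8.** *One has $\sum_{c\in\mathcal P_\lambda}w(c)=\chi^{-1}\sum_{c\in\mathcal P}w(c)$.*

*Proof.* We may view $c$ as the $G(\mathbb A_f)$-orbit of the pair $(x,g)=([h,1],\gamma)$, which consists of a point at infinite level and an element fixing it. The point $x$ is special, hence defined over $\overline{\mathbb Q}$.

Let $\tau\in\operatorname{Gal}(\overline{\mathbb Q}/E)$ act by $(x,g)\mapsto(\tau x,g)$. This commutes with the action of $G(\mathbb A_f)$. It preserves $g$ and the stabilizer $T_c(\mathbb Q)$ of the pair. So it permutes $\mathcal P$ and preserves $w$.

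The isomorphism $\operatorname{End}(A_x)_{\mathbb Q}\cong\operatorname{End}(A_{\tau x})_{\mathbb Q}$ induced by $\tau$ identifies $T_c$ with $T_{\tau c}$. It is compatible with the level structures, and hence with the two isomorphisms to $T$.

The Hodge cocharacter is the unique cocharacter of $T_c$ that splits the Hodge filtration on $H^1_{\rm dR}(A_x/\overline{\mathbb Q})$. The Hodge cocharacter of $\tau c$ is therefore $\tau(\mu_h)$. By Lemma 3.6 the Galois orbit of $\mu_h$ is its whole Weyl orbit. Thus on each Galois orbit in $\mathcal P$, the function $c\mapsto\lambda_c$ takes each of its $\chi$ possible values equally often. ∎

We use two known results on reduction modulo $p$. For $x\in\tilde S(k)$, let $I_x$ be the $\mathbb Q$-group of self-quasi-isogenies of $A_x$ that preserve the tensors.

**(R1)** ([Ki17, 1.4.13, 2.1.3]) Trivialize the isocrystal of $x$ with its tensors, and let $b'\sigma$ be its Frobenius. Put
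$$X(b')=\{a\in G(L)/G(O_L)\mid a^{-1}b'\sigma(a)\in G(O_L)\upsilon(p)G(O_L)\}.$$
There is a $G(\mathbb A_f^p)$-equivariant injection
$$\iota_x\colon I_x(\mathbb Q)\backslash X(b')\times G(\mathbb A_f^p)\longrightarrow\tilde S(k),$$
under which $\Phi$ corresponds to $(b'\sigma)^r$. The abelian variety at $\iota_x(a,a^p)$ comes with a quasi-isogeny from $A_x$ that preserves the tensors. Its Dieudonné module is the lattice given by $a$.

**(R2)** ([RZ, 1.20–1.21]; see also [Ko92, §§12–13]) Let $\bar x$ be the reduction of $x=[h,1]$, where $h$ factors through the torus $T_c$. The isocrystal of $\bar x$, with its tensors and its $T_c$-action, is the one defined by an element of $T_c(L)$ with Kottwitz invariant $(\mu_h^{-1})^\natural$.

**Lemma 3.9.** *One has $\mathcal N(f,\varphi)\ge\sum_{c\in\mathcal P_\lambda}w(c)$.*

*Proof.* Let $c=(h,\gamma)\in\mathcal P_\lambda$, with $\gamma$ conjugate to $\gamma_u$, and let $\bar x$ be the reduction of $x=[h,1]$. By (a) we have $\kappa_T(ub)=\lambda^\natural$. By (R2) and Lemma 3.4 we can therefore trivialize the isocrystal of $\bar x$ so that its Frobenius is $\delta_u\sigma$, the torus $T_c$ acts through $T'$, and $\gamma$ acts as $\mathrm N\delta_u$.

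Let $(a,a^p)\in G(\mathbb Q_q)\times G(\mathbb A_f^p)$ satisfy $a^{-1}\delta_u\sigma(a)\in D$, and put $y=\iota_{\bar x}(a,a^p)$. Then
$$\Phi(y)=\iota_{\bar x}(\gamma a,a^p)=\iota_{\bar x}(a,\gamma^{-1}a^p).$$
Hence $(y,(a^p)^{-1}\gamma a^p)$ is a twisted point. Its descent datum is $\gamma^{-1}(\delta_u\sigma)^r=\sigma^r$, so its invariant in $D$ is $a^{-1}\delta_u\sigma(a)$.

The centralizer of $\gamma$ in $I_{\bar x}$ is $T_c$, since $I_{\bar x,\mathbb Q_\ell}$ embeds in $G_{\mathbb Q_\ell}$. By (R1), two pairs $(a,a^p)$ give the same twisted point only if they have the same image in
$$T_c(\mathbb Q)\backslash G(\mathbb Q_q)\times G(\mathbb A_f^p)/G(\mathbb Z_q)\times K^p .$$
The contribution of these twisted points to $\mathcal N(f,\varphi)$ is therefore at least
$$\operatorname{vol}\bigl(T_c(\mathbb Q)\backslash T_c(\mathbb A_f)\bigr)\,TO_{\delta_u}(\varphi)\,O_\gamma(1_{K_\Sigma}\otimes f)\ \ge\ w(c).$$

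It remains to show that different elements of $\mathcal P_\lambda$ give different twisted points. Suppose that $c$ and $c'=(h',\gamma')$ give a common one. Then there is a quasi-isogeny $\psi\colon A_{\bar x}\to A_{\bar x'}$ that preserves the tensors and satisfies $\psi\gamma=\gamma'\psi$. The last equation can be checked on prime-to-$p$ Tate modules.

Trivialize both isocrystals $T$-equivariantly, with Frobenius $b\sigma$. Then $\psi$ becomes an element of $G(L)$ that conjugates $\gamma_u$ to $\gamma_{u'}$. By (b) this element lies in $T(L)$. So $\psi$ commutes with $T$.

The Hodge filtrations of the lifts $A_x$ and $A_{x'}$ are both split by the cocharacter $\lambda$ of $T$. Thus $\psi$ preserves them, and a multiple of $\psi$ lifts to characteristic $0$ ([BO, Thm. 3.15]). The lifted quasi-isogeny preserves the $\ell$-adic tensors, and hence the Betti tensors. Its Betti realization is an element of $G(\mathbb Q)$ carrying $(h,\gamma)$ to $(h',\gamma')$. So $c=c'$. ∎

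### 3.4 Proof of Theorem 3.3

Let $\varphi$ be small and take $f=t^j$. If the support of $t$ is large, Lemma 1.3 shows that the left side of (3.7) tends to $\chi\cdot\operatorname{vol}(\mathcal U)\int f_p$. Lemmas 3.5, 3.8 and 3.9 give
$$\liminf_{j\to\infty}\mathcal N(t^j,\varphi)\ge\operatorname{vol}(\mathcal U)\int\varphi .$$

The elements of $D$ with strongly regular norm form an open set of full measure. So every nonnegative test function dominates a finite sum of small ones whose integral is arbitrarily close to its own. The set $\mathcal U$ does not depend on the test function. Hence, for finitely many nonnegative test functions and suitable $\Sigma$ and $\Omega$,
$$\liminf_{j\to\infty}\mathcal N(t^j,\varphi)\ge\int\varphi-\varepsilon.\tag{3.10}$$

On the other hand, $H^\bullet(X^\vee)\subseteq H^\bullet(S)$ is generated by Chern classes of bundles defined over $\mathbb F_q$. By (3.2) and Lemma 1.3,
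$$\lim_{j\to\infty}\mathcal N(t^j,1)=\sum_iq^i\dim H^{2i}(X^\vee)=\#(G/P)(\mathbb F_q)=\int_D1 .$$
By linearity we may assume that $0\le\varphi\le1$. Applying (3.10) to both $\varphi$ and $1-\varphi$ proves the theorem. ∎

### 3.5 Euler Characteristics

**Proposition 3.11.** *Let $z\in\mathtt{Sht}_n(\mathbb F_q)$, and let $H^i_c(Y_z)_\alpha$ be the generalized eigenspace of $F$ for $\alpha\in\Lambda$. Then*
$$\sum_i(-1)^ie\bigl(H^i_c(Y_z)_\alpha\bigr)=\begin{cases}1,&\alpha=q^d,\\0,&\text{otherwise.}\end{cases}$$

*Proof.* Denote the left side by $e_\alpha$. We apply (3.2) to $\mathscr G=Rz_!\Lambda$, for which $H^\bullet(S,\zeta_n^*\mathscr G)=H_c^\bullet(Y_z)$. The function $\varphi=\varphi_{\mathscr G}$ counts the $\mathbb F_q$-isomorphisms from the truncation of $\delta$ to $z$. By its invariance and (2.1),
$$\int_D\varphi=\operatorname{vol}(D)\int_{G(\mathbb Z_q)}\varphi(g\upsilon(p))\,dg=\#(G/P)(\mathbb F_q)\,\frac{\#\mathcal E_n(\mathbb F_q)}{\#\mathcal L_n(\mathbb F_q)}=q^d .$$

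Let $\varepsilon>0$. Choose $\Sigma$ and $\Omega$ as in Theorem 3.3, with $\Sigma$ so large that $e_\Sigma=e$ on $H^\bullet_c(Y_z)$. Choose $t$ for this module as in Lemma 1.2. Then
$$\mathcal N(t^j,\varphi)=\sum_\beta c_\beta\beta^j,$$
where $\beta$ runs through the distinct eigenvalues of $t$ and $c_1=\sum_\alpha e_\alpha\alpha$.

This sequence is bounded, so $c_\beta=0$ for $|\beta|>1$. Its Cesàro means therefore tend to $c_1$, and Theorem 3.3 gives $|c_1-q^d|\le\varepsilon$. Hence $\sum_\alpha e_\alpha\alpha=q^d$.

The same argument over $\mathbb F_{q^s}$ gives $\sum_\alpha e_\alpha\alpha^s=q^{ds}$ for all $s\geq1$. The claim follows. ∎

## 4. The Cohomology of Igusa Varieties

### 4.1 The Igusa Sheaf

Let $\mathcal B\subseteq\mathrm{Bun}_{G,k}$ be the open substack whose points are $B(G,\mu^{-1})$, and let $i_b$ be the inclusion of the stratum of $b$. Complexes on this stratum are complexes of smooth representations of $J_b(\mathbb Q_p)$. Let $O$ be the ring of integers of a finite extension of $\mathbb Q_\ell(\sqrt p)$, and put $\Lambda_m=O/\ell^m$.

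The Igusa stack of level $K^p$ maps to $\mathcal B$, and it carries finite étale Hecke correspondences over $\mathcal B$. Let $\mathscr F_m$ be the derived direct image of $\Lambda_m$ on $\mathcal B$. The unit map $\Lambda_m\to\mathscr F_m$ is Hecke equivariant, where $\mathcal H$ acts on the source by the degree.

**Theorem 4.1** ([DHKZ, §8]).

1. *There are isomorphisms $i_b^*\mathscr F_m\cong R\Gamma(\mathrm{Ig}_b,\Lambda_m)$, compatible with $J_b(\mathbb Q_p)$ and with Hecke operators.*
2. *As $S$ is proper, $\mathscr F_m$ is perverse: $i_b^*\mathscr F_m$ lies in degrees $\le d_b$ and $i_b^!\mathscr F_m$ lies in degrees $\ge d_b$.*

We also use the following facts from [FS, IV.1, VII.7].

**(B1)** The stack $\mathrm{Bun}_G$ and the stratum of $b$ are cohomologically smooth of dimensions $0$ and $-d_b$. So $i_b^!\Lambda_m$ is concentrated in degree $2d_b$.

**(B2)** On $D_{\rm lis}(\mathcal B,O)$, the functor $i_b^*$ has a left adjoint $i_{b\sharp}$ with $i_b^*i_{b\sharp}=\mathrm{id}$. Its values are supported on the strata $b'\le b$.

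**(B3)** An object of $D_{\rm lis}(\mathcal B,O)$ is compact if and only if each of its stalks lies in the thick subcategory generated by the representations $\text{c-Ind}_U^{J_b(\mathbb Q_p)}O$, with $U$ open and pro-$p$.

### 4.2 Comparison with the Constant Sheaf

**Theorem 4.2.** *Let $b\in B(G,\mu^{-1})$ and let $U\subseteq\Gamma$ be an open subgroup. Then $\mathrm{Ig}_b$ is nonempty. The modules $H^i(\mathrm{Ig}_b/U)$ for $i>0$ are negligible, and so is the quotient of $H^0(\mathrm{Ig}_b/U)$ by the constants.*

*Proof.* It suffices to treat arbitrarily small pro-$p$ subgroups $U$. Put
$$P_{b,U}=i_{b\sharp}\,\text{c-Ind}_U^{J_b(\mathbb Q_p)}O,\qquad Q_{b,U}=i_{b!}\,\text{c-Ind}_U^{J_b(\mathbb Q_p)}O .$$

Let $A$ be a compact object supported on an open union of strata. Then $A$ lies in the thick subcategory generated by the $P_{b,U}$ with $b$ in that union. This follows by induction from (B2) and (B3): take $b$ maximal in the union and pass to the cone of $i_{b\sharp}i_b^*A\to A$.

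For compact $A$, define
$$M^i(A)=\Bigl(\varprojlim_m\operatorname{Hom}(A\otimes^L\Lambda_m,\mathscr F_m[i])\Bigr)\otimes_O\Lambda .$$
Define $N^i(A)$ in the same way with $\Lambda_m$ in place of $\mathscr F_m$. The groups in these limits are finite for $A=P_{b,U}$, hence for all compact $A$. So $M^\bullet$ and $N^\bullet$ are cohomological functors with values in $\mathcal H$-modules. The unit map gives a natural transformation $N^\bullet\to M^\bullet$.

Theorem 4.1 and (B1) give the following.

* $M^i(P_{b,U})=H^i(\mathrm{Ig}_b/U)$, and this vanishes for $i>d_b$.
* $N^\bullet(P_{b,U})=\Lambda$ in degree $0$, and it maps to the constants.
* $M^i(Q_{b,U})=0$ for $i<d_b$, and $N^i(Q_{b,U})=0$ for $i\neq2d_b$.

The objects $A$ for which $N^\bullet(A)\to M^\bullet(A)$ is an equivalence form a thick subcategory $\mathcal C$. The theorem says that all $P_{b,U}$ lie in $\mathcal C$. We prove this by induction on $b$.

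Let $A$ be the fiber of the natural map $P_{b,U}\to Q_{b,U}$. It is compact and supported on the strata $b'<b$, so $A\in\mathcal C$ by induction. For $0\le i<d_b$ consider the square
$$\begin{array}{ccc}N^i(P_{b,U})&\longrightarrow&N^i(A)\\ \downarrow&&\downarrow\\ M^i(P_{b,U})&\longrightarrow&M^i(A).\end{array}$$
The upper arrow is bijective because $i+1<2d_b$. The lower arrow is injective because $M^i(Q_{b,U})=0$. The right arrow is an equivalence. Hence the left arrow is an equivalence. Only the degree $i=d_b$ remains.

Now take $U=\Gamma_n$ with $n$ large. Let $z\in\mathtt{Sht}_n(k)$ be the truncation of $b$. It is defined over some $\mathbb F_q$ as in Section 3. Proposition 3.11 shows that $Y_z$, and hence $\mathrm{Ig}_b$, is nonempty.

Let $R$ be the cokernel of $N^{d_b}(P_{b,U})\to M^{d_b}(P_{b,U})$. By Proposition 3.11, Lemma 2.3 and Poincaré duality,
$$1=\sum_i(-1)^ie\bigl(H_c^i(Y_z)\bigr)=m_n\sum_i(-1)^ie\bigl(H^i(\mathrm{Ig}_b/\Gamma_n)\bigr)=m_n\bigl(1+(-1)^{d_b}e(R)\bigr).$$
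Both factors on the right are integers, and $m_n>0$. So $m_n=1$ and $e(R)=0$. The groups $\Gamma_n$ become arbitrarily small, which completes the induction. ∎

Theorem 3 follows by letting $K^p$ and $U$ vary. Taking $U=\Gamma$ shows that the only Hecke invariant cohomology classes on a central leaf are the constants.

## 5. Tautological Rings of Strata

### 5.1 Matsushima's Theorem

The dualizing complexes of $S$ and $\mathtt{Sht}_n$ are $\Lambda(d)[2d]$ and $\Lambda$. Adjunction therefore gives a trace map
$$\operatorname{Tr}\colon R\zeta_{n!}\Lambda\longrightarrow\Lambda(-d)[-2d].$$
Hecke correspondences are finite étale and lie over $\mathtt{Sht}_n$, so $\operatorname{Tr}\circ f=\deg(f)\operatorname{Tr}$ for $f\in\mathcal H$.

**Theorem 5.1.** *For all $n\ge1$ and $\mathscr G\in D^b_c(\mathtt{Sht}_n,\Lambda)$, the trace map*
$$H^i(S,\zeta_n^*\mathscr G)\longrightarrow H_c^{i-2d}(\mathtt{Sht}_n,\mathscr G)(-d)$$
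*is surjective with negligible kernel.*

*Proof.* By (2.2) and the projection formula we may assume that $n\ge n_0$. Let $z\in\mathtt{Sht}_n(k)$. By Lemma 2.3 and Theorem 4.2, the fiber $Y_z$ is nonempty of some pure dimension $d'$. Moreover $H^i_c(Y_z)$ is negligible for $i\ne2d'$, and $e(H_c^{2d'}(Y_z))=1$. The eigenvalues of $F$ in top degree have modulus $q^{d'}$, so Proposition 3.11 gives $d'=d$.

Locally for the smooth topology, $\zeta_n$ is thus the perfection of a morphism of smooth varieties all of whose fibers have the expected dimension. Such a morphism is flat. Its trace map is given on each fiber by the multiplicities of the components, so it is surjective on every stalk.

It follows that the sheaves $R^i\zeta_{n!}\Lambda$ for $i\ne2d$, and the kernel of $R^{2d}\zeta_{n!}\Lambda\to\Lambda(-d)$, have negligible stalks. By constructibility, only finitely many isomorphism classes of $\mathcal H$-modules occur among these stalks. So the sheaves themselves are negligible.

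The Leray spectral sequence and the projection formula now show that the map in the theorem is an equivalence. Its cokernel is negligible and $\mathcal H$ acts on it by the degree, so the cokernel is zero. ∎

In particular, let $\mathcal Z\subseteq\mathtt{Sht}_n$ be locally closed. The largest quotient of $H^i_c(\zeta_n^{-1}\mathcal Z)$ on which $\mathcal H$ acts by the degree is $H_c^{i-2d}(\mathcal Z)(-d)$. For $n\ge n_0$ this applies to every Newton stratum. The answer depends only on $G_{\mathbb Z_p}$, $\mu$ and $\mathcal Z$.

**Theorem 5.2.** *For $\mathscr G\in D^b_c(G\text{-}\mathtt{Zip}^\mu,\Lambda)$, the map*
$$\zeta^*\colon H^i(G\text{-}\mathtt{Zip}^\mu,\mathscr G)\longrightarrow H^i(S,\zeta^*\mathscr G)$$
*is injective with negligible cokernel. Its image is the space of Hecke invariant classes.*

*Proof.* Since $\zeta$ is smooth and $S$ is proper, $\zeta^*$ is Verdier dual to the trace map for the dual of $\mathscr G$. So the first assertion follows from Theorem 5.1 with $n=1$. The image consists of invariant classes, and a negligible module has no nonzero invariants. ∎

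### 5.2 Applications

**Corollary 5.3.**

1. *For every Ekedahl-Oort stratum, $H^\bullet(S_w)^{\mathcal H}=\Lambda$, in degree $0$.*
2. *Let $Z$ be a closed union of Ekedahl-Oort strata. Restriction $H^\bullet(X^\vee)\to H^\bullet(Z)^{\mathcal H}$ is surjective. Its kernel consists of the classes that pair to zero with all $[\overline S_w]$ for $S_w\subseteq Z$. These cycle classes form a basis of the Hecke invariant homology of $Z$.*

*Proof.* The point of $G\text{-}\mathtt{Zip}^\mu$ below $S_w$ has a stabilizer whose identity component is unipotent of dimension $d-\dim S_w$. By Theorem 5.1, integration $H^\bullet_c(S_w)\to\Lambda[-2\dim S_w]$ is an equivalence. Poincaré duality gives (1).

Now work modulo negligible modules. The compactly supported cohomology of each stratum lies in even degree, so the excision sequences break into short exact sequences. Hence $H^\bullet(S)\to H^\bullet(Z)$ has negligible cokernel. Moreover, evaluation on the $[\overline S_w]$ with $S_w\subseteq Z$ is an equivalence
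$$H^\bullet(Z)\longrightarrow\bigoplus_{S_w\subseteq Z}\Lambda[-2\dim S_w].$$
It is injective on invariant classes. By Lemma 1.3 its composition with $H^\bullet(X^\vee)\to H^\bullet(Z)$ is surjective. This proves the assertions on cohomology, and dualizing the equivalence gives the assertion on homology. ∎

Thus the algorithm of [WZ] for the classes $[\overline S_w]$ computes the whole Hecke invariant cohomology ring of $Z$.

**Corollary 5.4.** *For $\mathscr G,\mathscr G'\in D^b_c(G\text{-}\mathtt{Zip}^\mu,\Lambda)$, one has*
$$\operatorname{Hom}(\mathscr G,\mathscr G')=\operatorname{Hom}(\zeta^*\mathscr G,\zeta^*\mathscr G')^{\mathcal H}.$$

*Proof.* Apply Theorem 5.2 to $R\mathcal Hom(\mathscr G,\mathscr G')$, whose formation commutes with smooth pullback. ∎

Finally, the convergence statement of Lemma 1.3 also has an analogue on the strata.

**Proposition 5.5.** *Let $\mathscr G\in D^b_c(G\text{-}\mathtt{Zip}^\mu,\Lambda)$. There is an averaging operator whose powers converge on $H^\bullet(S,\zeta^*\mathscr G)$ to a projector onto $H^\bullet(G\text{-}\mathtt{Zip}^\mu,\mathscr G)$.*

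*Proof.* We first show that all eigenvalues of an averaging operator $t$ have modulus at most $1$. By dévissage we may assume that $\mathscr G$ is simple perverse. It is then the intermediate extension of a local system with finite monodromy, so it is defined and pure over some $\mathbb F_q$. By Deligne's purity theorem, each eigenvalue of $F$ on $H^\bullet(S,\zeta^*\mathscr G)$ occurs in only one degree.

For each $s\ge1$, formula (3.2) over $\mathbb F_{q^s}$ bounds the trace of $F^st^j$ by a multiple of $\mathcal N(t^j,1)$. The latter is bounded in $j$ by Lemma 1.3. Varying $s$, we see that the trace of $t^j$ on each generalized eigenspace of $F$ is bounded. This proves the bound on the eigenvalues.

Now choose $t$ as in Lemma 1.2. By Theorem 5.2, its generalized eigenspace for $1$ is $H^\bullet(G\text{-}\mathtt{Zip}^\mu,\mathscr G)$, on which it acts as the identity. All other eigenvalues of $(1+t)/2$ have modulus less than $1$, so this operator has the required property. ∎

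**Example 5.6.** Let $S$ be the PEL Shimura variety of a totally indefinite quaternion division algebra over a totally real field of degree $d$, and let $p$ be inert in that field. The zip datum is that of the Hilbert-Blumenthal case in [WZ]. The tautological ring, with coefficients in $\Lambda$, is
$$\Lambda[z_i\mid i\in\mathbb Z/d\mathbb Z]/(z_i^2).$$
The closed stratum $Z_I$ attached to $I\subseteq\mathbb Z/d\mathbb Z$ has class $\prod_{i\in I}(z_i-pz_{i+1})$.

The classes of the strata in $Z_I$ span the ideal generated by $[Z_I]$. So by Corollary 5.3, $H^\bullet(Z_I)^{\mathcal H}$ is the quotient of the tautological ring by the annihilator of $[Z_I]$. Its Poincaré polynomial is $(1+x^2)^{d-\#I}$.
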